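\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scA}{\mathcal{A}}
\newcommand{\scG}{\mathcal{G}}
\newcommand{\scK}{\mathcal{K}}
\newcommand{\scQ}{\mathcal{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\rel}{\mathrm{rel}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\ddiv}{div}

\title[Properness of moduli of stable maps]{Properness and compactification of moduli of stable maps in higher dimensions}
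\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dervan and Ross constructed a projective moduli space of canonically polarised stable maps from $n$-dimensional pairs to $(Y,H)$, assuming that $H$ is sufficiently ample. We replace this assumption by a necessary and sufficient condition, valid for every nef $H$. The condition holds if every rational curve in $Y$ has $H$-degree greater than $\min\{n,\dim Y\}$, and this bound is optimal for all $n$ and $\dim Y$. For an arbitrary ample $H$ we compactify the moduli space by a projective moduli space of quasimaps, and we prove that the CM line bundle is ample.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Foreword}

The stability of a map depends on how much weight is given to its target. The purpose of this paper is to determine exactly how much weight is needed for stable maps to have compact moduli, and to describe the limits that appear when the weight is smaller.

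Let $Y$ be a complex projective scheme with a nef $\Q$-line bundle $H$. Fix $n\geq 1$ and a possibly empty vector $a=(a_i)$ of rational numbers in $(0,1]$. A \emph{stable map} to $(Y,H)$ is a morphism $p:(X,D)\to Y$ from a connected projective semi-log canonical (slc) pair of dimension $n$, with $D=\sum a_iD_i$, such that
$$L=K_X+D+p^*H$$
is ample. For ample $H$ these are the canonically polarised K-stable maps of Dervan--Ross \cite{DR}. After fixing a volume $v$, they form a separated Deligne--Mumford stack $\M_{n,a,v}(Y,H)$ with quasi-projective coarse space (see Section \ref{sec:maps}). The main theorem of \cite{DR}, which extends work of Kontsevich for curves and Alexeev for surfaces \cite{Ale}, asserts that this space is projective when $D$ is integral and $H-2nA$ is nef for some ample line bundle $A$.

Some hypothesis is needed. When $n=1$ a degeneration can acquire a rational tail $C$, on which $L$ has degree $H.C-1$. We shall see that the following objects are the only obstruction in any dimension.

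\begin{definition}[Tails]
A \emph{tail} over $Y$ consists of a smooth projective variety $Z$ of positive dimension, a morphism $g:Z\to Y$ which is generically finite onto its image, and an effective $\Q$-divisor $N$ with simple normal crossing support, such that $N\sim_\Q g^*A$ for some ample $\Q$-line bundle $A$ on $Y$. We always write $F$ for the reduced divisor $\Supp N$.
\end{definition}

\begin{theorem}[Criterion for properness]\label{thm:criterion}
Let $H$ be nef. The following are equivalent.
\begin{enumerate}[(i)]
\item For all $a$ and $v$, the stack $\M_{n,a,v}(Y,H)$ is proper with projective coarse space.
\item For all $v$, the stack $\M_{n,\emptyset,v}(Y,H)$ of stable maps with $D=0$ is proper.
\item For every tail over $Y$ of dimension at most $n$, the divisor $K_Z+F+g^*H$ is big.
\end{enumerate}
\end{theorem}

In particular the nef classes satisfying $(i)$ form a convex set, which is preserved by adding nef classes and is independent of $n$ once $n\geq\dim Y$. A bend-and-break argument on tails turns the criterion into explicit bounds.

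\begin{theorem}[Optimal bounds]\label{thm:bounds}
Let $H$ be nef.
\begin{enumerate}[(i)]
\item If the conditions of Theorem \ref{thm:criterion} fail, then for some $1\leq d\leq n$ there is a $d$-dimensional subvariety of $Y$ covered by rational curves of $H$-degree at most $d$. Hence the conditions hold if
$$H.C>\min\{n,\dim Y\}\quad\text{for every rational curve } C\subset Y.$$
\item If the conditions hold, then $H.C>1$ for every rational curve $C\subset Y$.
\item For $Y=\prod_i\pr^{r_i}$ with $r_i\geq 1$ and $H=\scO(c_1,c_2,\ldots)$, the conditions hold if and only if $c_i>\min\{n,r_i\}$ for every $i$.
\end{enumerate}
\end{theorem}

\begin{center}
*
\end{center}

When the criterion fails, the missing limits are maps with base points. Any ample $\Q$-line bundle can be written as $H=cA$, where $c\in\Q_{>0}$ and $A$ is the hyperplane bundle of an embedding $Y\subset\pr^r$. A \emph{stable quasimap} consists of $(X,D)$, a divisorial sheaf $\scA$ on $X$, and $r+1$ sections of $\scA$ satisfying the equations of $Y$. We require that $(X,D+\frac ck\sum_{j=1}^kG_j)$ be a stable pair, where $k$ is large and the $G_j$ are general members of the linear system. Thus $L=K_X+D+c\scA$ is ample, although $\scA$ need not be $\Q$-Cartier. Families are described in Definition \ref{def:quasimap}.

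\begin{theorem}[Compactification]\label{thm:quasimaps}
Let $H=cA$ as above, with $c>0$ arbitrary. Stable quasimaps of dimension $n$, with coefficients $a$ and volume $L^n=v$, form a proper Deligne--Mumford stack $\scQ$ which contains $\M_{n,a,v}(Y,H)$ as an open substack. The coarse space of $\scQ$ is projective, and the CM line bundle on it is ample.
\end{theorem}

In particular the CM line bundle on the moduli space of stable maps is ample for every ample $H$. This was expected in \cite[Section 5.2]{DR}. The stack $\scQ$ depends on $c$ and on the embedding, and we do not claim that stable maps are dense in it.

\subsection{Comparison with other work}

The constant $2n$ in \cite{DR} is the classical bound for the length of an extremal ray. Jovinelly--Lehmann--Riedl have since proved the optimal form of bend-and-break \cite{JLR}, and with Fujino they show that an $n$-dimensional slc pair with an extremal ray of length greater than $n$ has underlying variety $\pr^n$ \cite{FJLR}. Inserting the results of these papers into the argument of \cite{DR} gives properness when all rational curves have degree greater than $\min\{n,\dim Y+1\}$. The numerical bound in Theorem \ref{thm:bounds} $(i)$ therefore goes beyond their consequences only when $n\geq \dim Y$. Theorem \ref{thm:criterion} is of a different nature, since properness is not determined by the least degree of a rational curve (Remark \ref{rmk:quadric}).

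Our bend-and-break argument follows Miyaoka--Mori \cite{MM}, using deformations that preserve the intersection with a boundary as in Keel--McKernan \cite{KeM}. The idea of breaking off a rational curve at each of many fixed points is central to \cite{JLR}. Here the boundary allows us to do this with a one-parameter family.

For curves, quasimap compactifications are due to Musta\c{t}\u{a}--Musta\c{t}\u{a} \cite{MuMu} and Ciocan-Fontanine--Kim--Maulik \cite{CKM}, among others. Their K-stability, CM line bundles and wall-crossing are studied by Hashizume, Hattori and Maeda \cite{HH,Hat,HM}, and our definition extends the canonically polarised case of theirs to higher dimensions. Abban--Hattori construct K-moduli of linear systems on log Fano pairs \cite{AH}, with a different stability condition. Theorem \ref{thm:quasimaps} is deduced from the moduli theory of stable pairs \cite{Kol23} and from the positivity theorem of Patakfalvi--Xu \cite{PX}.

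\subsection{Notation}

The ground field is $\C$, and we use the terminology of \cite{KM,Kol13}. Pullbacks of line bundles from $Y$ are often left implicit. The symbol $(T,0)$ denotes a smooth pointed affine curve, which we shrink freely around $0$, and $T^\circ=T\setminus\{0\}$. For $X\to T$ we write $X_0$ for the central fibre and $X^\circ$ for its complement. Our stacks are of finite type over $\C$, so properness can be tested on such curves, allowing finite base change.

\section{Moduli spaces of quasimaps}

\subsection{Preliminaries on stable pairs}

Let $X\to S$ be flat and projective, with connected demi-normal fibres of pure dimension $n$. An open set $U\subset X$ is \emph{large} if its complement has codimension at least two in every fibre. Functions on such a set extend uniquely to $X$. A \emph{divisorial sheaf} is the pushforward of a line bundle on a large open set. A \emph{relative Mumford divisor} is the closure of a relative effective Cartier divisor on a large open set, such that $X\to S$ is smooth at the generic points of its fibres. Both are pulled back by first restricting to the large open set.

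A \emph{stable pair} is a projective slc pair with ample log canonical divisor. We use Koll\'ar's notion of a \emph{stable family} $(X,\Delta=\sum b_i\Delta_i)\to S$ \cite[Section 8.2]{Kol23}. The $\Delta_i$ are K-flat relative Mumford divisors, $K_{X/S}+\Delta$ is $\Q$-Cartier, the fibres are stable pairs, and the log pluricanonical sheaves satisfy Koll\'ar's base change condition. We need the following facts.

\begin{enumerate}[(K1)]
\item For fixed dimension, rational coefficients and volume, stable families form a proper Deligne--Mumford stack with projective coarse space \cite[Chapter 8]{Kol23}, \cite{HMX,Fuj18,KP}.
\item Over a normal base, K-flatness and the base change condition follow from the other conditions \cite[Chapters 4 and 7]{Kol23}.
\item K-flatness is preserved by linear equivalence of relative Mumford divisors \cite[Section 7.1]{Kol23}. When $K_{X/S}+\Delta$ is $\Q$-Cartier, having slc fibres is an open condition \cite[Corollary 4.45]{Kol23}.
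\item The condition that the pullback of a divisorial sheaf be invertible is represented by a finite disjoint union of locally closed subschemes of $S$ \cite[Section 3.3]{Kol23}.
\item Let $\pi:(X,\Delta)\to S$ be a stable family over a normal projective variety, in which each isomorphism class of pairs occurs finitely often. Then $\pi_*((K_{X/S}+\Delta)^{n+1})$ is ample \cite[Theorem 1.2]{PX}.
\end{enumerate}

We also use the following standard observation.

\begin{lemma}\label{lem:algebra}
For $i=1,2$, let $X_i$ be normal, flat and projective over $T$, with $(X_i,\Delta_i+X_{i,0})$ log canonical. Suppose $\mu:X_1^\circ\to X_2^\circ$ is a birational morphism over $T^\circ$ such that $K_{X_1^\circ}+\Delta_1-\mu^*(K_{X_2^\circ}+\Delta_2)$ is effective and exceptional. Then the two spaces $H^0(X_i,m(K_{X_i}+\Delta_i+X_{i,0}))$ coincide for sufficiently divisible $m$. If the $X_i$ map compatibly to $Y$, the same holds after adding a $\Q$-line bundle pulled back from $Y$.
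\end{lemma}

\begin{proof}
The sections over $T^\circ$ agree. View such a section as a rational $m$-canonical form. It extends to $X_i$ if and only if it has a pole of order at most $m$ along every divisorial valuation lying over $0$. Indeed, this is necessary by log canonicity, and sufficient because each component of $X_{i,0}$ has coefficient one. The condition does not depend on $i$. In the twisted case, trivialise the line bundle near the centre of the valuation on $Y$.
\end{proof}

\subsection{Moduli}

Fix $Y\subset\pr^r$ with $r\geq 1$, and $c\in\Q_{>0}$. Set $V=H^0(\pr^r,\scO(1))$, and fix an integer $k\geq\max\{r+1,2c\}$. Let $\Lambda\subset V^k$ be the open set of tuples $\ell=(\ell_1,\ldots,\ell_k)$ which span $V$.

\begin{definition}[Stable quasimaps]\label{def:quasimap}
A \emph{family of stable quasimaps} over $S$ consists of $X\to S$ as above, relative Mumford divisors $D_i$, a divisorial sheaf $\scA$, and a linear map $s:V\to H^0(X,\scA)$, such that:
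\begin{enumerate}[(i)]
\item $s$ satisfies the homogeneous equations of $Y$ wherever $\scA$ is invertible;
\item locally on $S$ there is an $\ell\in\Lambda$ for which the $G_j=\ddiv s(\ell_j)$ are relative Mumford divisors and $(X,\Delta_\ell)\to S$ is a stable family, where
$$\Delta_\ell=D+\frac ck\sum_{j=1}^kG_j,\qquad D=\sum a_iD_i.$$
\end{enumerate}
An isomorphism of families is an isomorphism of the data $(X,D_i,\scA)$ preserving $s$. We set $L=K_{X/S}+D+c\scA$, and write $\scQ$ for the stack of families whose fibres have dimension $n$ and volume $L^n=v$.
\end{definition}

The next lemma shows that $(ii)$ can be tested with a general $\ell$, and that it is local in the flat topology.

\begin{lemma}\label{lem:open}
Given a family of stable quasimaps over $S$, the condition that $(X,\Delta_\ell)$ be a stable family is represented by an open subscheme of $S\times\Lambda$ which surjects onto $S$.
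\end{lemma}

\begin{proof}
Work over $S\times \Lambda$, and let $U$ be a large open set on which $\scA$ is invertible. The union of $X\setminus U$ with the zero locus of $s(\ell_j)$ is closed. The divisor $G_j$ is a relative Mumford divisor exactly when this closed set has fibres of dimension at most $n-1$, and meets the singular locus of each fibre in dimension at most $n-2$. This is an open condition. Where it holds, $G_j$ is linearly equivalent, locally on the base, to the corresponding divisor in Definition \ref{def:quasimap} $(ii)$. The log pluricanonical sheaves are therefore unchanged, and the result follows from (K3).
\end{proof}

\begin{proposition}\label{prop:algebraic}
The stack $\scQ$ is a separated Deligne--Mumford stack of finite type.
\end{proposition}

\begin{proof}
Let $\scQ'\subset\scQ\times\Lambda$ be the open substack given by Lemma \ref{lem:open}. Let $\scK$ be the stack of stable pairs of dimension $n$ and volume $v$, with coefficients $(a,c/k,\ldots,c/k)$. We claim that $\scQ'\to\scK\times\Lambda$ is representable, separated and of finite type.

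Take a stable family $(X,D+\frac ck\sum G_j)\to S$ and a morphism $\ell:S\to\Lambda$. In a lift to $\scQ'$, the section $s(\ell_1)$ identifies $\scA$ with $\scO(G_1)$. A lift is thus the same as a choice of trivialisations $f_j=s(\ell_j)/s(\ell_1)$ of the sheaves $\scO(G_1-G_j)$, such that $(1,f_2,\ldots,f_k)$ satisfies the equations of the embedding $\ell:Y\times S\hookrightarrow\pr^{k-1}_S$.

By (K4) we may assume that the sheaves $\scO(G_1-G_j)$ are invertible. Sections of a line bundle on a flat projective family are represented by an affine $S$-scheme of finite type, in which the trivialisations form an open subset. Each equation asks for the vanishing of a regular function on $X\setminus G_1$. Locally on the base, choose a relative effective Cartier divisor containing $G_1$, and multiply the function by a high power of its defining section. We obtain a section of a line bundle on $X$, whose vanishing after any base change is equivalent to that of the function. This is a closed condition, which proves the claim.

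Consequently $\scQ'$ and its fibres $\scQ_\ell$ over closed points $\ell\in\Lambda$ are separated Deligne--Mumford stacks of finite type. By Lemma \ref{lem:open} the $\scQ_\ell$ are open substacks of $\scQ$, and any two points of $\scQ$ lie in a common one, since $\Lambda$ is irreducible. So $\scQ$ is a separated Deligne--Mumford stack, locally of finite type. It is quasi-compact because $\scQ'\to\scQ$ is surjective.
\end{proof}

We shall compute on resolutions as follows. Given a stable quasimap, or a family over $T^\circ$, let $\mu:\tilde X\to X$ be a resolution of the normalisation on which $s$ induces a morphism $p:\tilde X\to Y$. Put $\tilde G_j=p^*\{\ell_j=0\}$ and define $\Xi$ by
\begin{equation}\label{eq:xi}
\mu^*(K_X+\Delta_\ell)=K_{\tilde X}+\Xi+\frac ck\sum_j\tilde G_j.
\end{equation}
Changing $\ell$ changes $\sum G_j$ and $\sum \tilde G_j$ by the divisor of the same rational function, so $\Xi$ is independent of $\ell$. Its coefficients are at most one, and are non-negative along divisors which are not $\mu$-exceptional. Let $\Xi^+\geq\Xi$ be the boundary obtained by giving every exceptional divisor coefficient one. We choose $\mu$ so that $\Xi^+$ has simple normal crossing support.

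\begin{proposition}\label{prop:proper}
The stack $\scQ$ is proper.
\end{proposition}

\begin{proof}
Take a family $X^\circ\to T^\circ$. By semistable reduction \cite[Theorem 7.17]{KM}, after a finite base change we can choose the resolution above to be the restriction of a smooth $\tilde X$, projective over $T$, such that $p$ extends to $\tilde X$, the fibre $\tilde X_0$ is reduced, and $\tilde X_0+\Xi^+$ has simple normal crossing support.

Now choose $\ell$ general. Then no $\tilde G_j$ contains a component of $\tilde X_0$, and by Bertini's theorem
\begin{equation}\label{eq:semistable}
\Big(\tilde X,\ \Xi^++\frac ck\sum\tilde G_j+\tilde X_0\Big)
\end{equation}
is log canonical. These properties persist under further finite base change. By Lemma \ref{lem:open} and (K1), after such a base change $(X^\circ,\Delta_\ell)$ extends to a stable family $(X,D+\frac ck\sum G_j)\to T$.

By Lemma \ref{lem:algebra}, the normalisation of $X$ is the log canonical model of \eqref{eq:semistable} over $T$. A log canonical model extracts no divisors, so every component of $X_0$ is the birational transform of a component of $\tilde X_0$. Hence $f_j=s(\ell_j)/s(\ell_1)$ is a unit at the generic points of $X_0$. It therefore trivialises $\scO(G_1-G_j)$ outside a subset of codimension two, and so on all of $X$, which is $S_2$. The $f_j$ satisfy the equations of $Y$ because they do so on $X^\circ$ and $X$ is reduced. By the description in the previous proof, they define a family of stable quasimaps over $T$ extending the given one.
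\end{proof}

\subsection{The CM line bundle}

The \emph{CM line bundle} of a family $\pi:X\to S$ of stable quasimaps is the Deligne pairing $\lambda=\langle L,\ldots,L\rangle$ of $n+1$ copies of $L$. Equivalently it is the leading term of the Knudsen--Mumford expansion of $L$, and over a normal base $c_1(\lambda)=\pi_*(L^{n+1})$. For stable maps this is the line bundle considered in \cite[Section 5.2]{DR}, up to a positive factor. It defines a $\Q$-line bundle on $\scQ$, which descends to the coarse space by Proposition \ref{prop:algebraic}.

One cannot simply apply (K5) to $(X,\Delta_\ell)$, since over a complete base there need not be a single $\ell$ that works for every fibre. We use all $\ell$ at once.

\begin{proposition}\label{prop:CM}
The CM line bundle is ample on the coarse space of $\scQ$.
\end{proposition}

\begin{proof}
Let $|V|\cong\pr^r$ be the space of lines in $V$, and let $P=|V|^k$. Fix a smooth hypersurface $B\subset|V|$ of degree $2r+2$, so that $\Aut(|V|,B)$ is finite. Let $B_j\subset P$ be its pullback from the $j$-th factor. Given a stable quasimap, let $\scG_j\subset X\times P$ be the zero divisor of the section $(x,\ell)\mapsto s(\ell_j)(x)$ of $\scA\boxtimes\scO_j(1)$, and set
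$$\Delta^P=D\times P+\frac ck\sum_j\scG_j+\frac12\sum_jX\times B_j.$$
Since $K_P+\frac12\sum B_j\sim_\Q0$, we have
\begin{equation}\label{eq:product}
K_{X\times P}+\Delta^P\sim_\Q L+L_P,\qquad L_P=\tfrac ck\,\scO_P(1,\ldots,1).
\end{equation}

We first claim that $(X\times P,\Delta^P)$ is a stable pair. By \eqref{eq:xi}, its crepant pullback to $\tilde X\times P$ has boundary
$$\Xi\times P+\frac ck\sum\tilde\scG_j+\frac12\sum\tilde X\times B_j,$$
where $\tilde\scG_j$ is a bundle of hyperplanes in the $j$-th factor over $\tilde X$. As $c/k\leq 1/2$, this is at most the average of $\Xi\times P+\sum\tilde\scG_j$ and $\Xi\times P+\sum\tilde X\times B_j$. Both have simple normal crossing support and coefficients at most one. The pair is thus slc, and ampleness follows from \eqref{eq:product}.

We next claim that only finitely many quasimaps give the same pair. A pair has finitely many markings with given coefficients, so it suffices to consider isomorphisms $\Phi:X\times P\to X'\times P$ preserving each marked divisor. The linear system $|X\times B_j|$ defines the projection to the $j$-th factor of $P$, so $\Phi$ covers an element of the finite group $\Aut(|V|,B)^k$.

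Suppose this element is the identity. Then by \eqref{eq:product}, $\Phi$ is a morphism from $P$ to the scheme of isomorphisms $(X,mL)\to(X',mL')$, for sufficiently divisible $m$. This scheme is affine, so $\Phi=\phi\times\mathrm{id}_P$. The divisor $\scG_1$ determines $\scA\boxtimes\scO_1(1)$ together with its section, and hence determines $(\scA,s)$. So $\phi$ is an isomorphism of quasimaps. It follows that at most $|\Aut(|V|,B)|^k$ quasimaps give the same marked pair.

Now take a finite surjective morphism $S\to\scQ$ from a normal scheme \cite[Theorem 16.6]{LMB}, and work on one component of $S$. It is proper by Proposition \ref{prop:proper}. By the first claim and (K2), the construction gives a stable family $\Pi:(X\times P,\Delta^P)\to S$. By the second claim, each isomorphism class occurs finitely often in it. Then $S$ is projective by (K1), and by (K5) the class
$$\Pi_*\big((L+L_P)^{n+rk+1}\big)=\binom{n+rk+1}{n+1}\,(L_P^{rk})\;c_1(\lambda)$$
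is ample. The Nakai--Moishezon criterion for proper algebraic spaces \cite[Theorem 3.11]{Kol90} now shows that $\lambda$ is ample on the coarse space.
\end{proof}

\subsection{Stable maps and their limits}\label{sec:maps}

In a family of stable quasimaps, $s(\ell_j)$ trivialises $\scA$ on $X\setminus G_j$. Thus $\bigcap_j\Supp G_j$ is the locus where $\scA$ fails to be a line bundle generated by $s$. By Chevalley's semicontinuity theorem the fibres of $G_j$ have pure dimension $n-1$, so this \emph{base locus} commutes with base change. The families with empty base locus therefore form an open substack of $\scQ$. For such a family $s$ defines a morphism $p:X\to Y$ with $\scA=p^*A$, and the fibres are stable maps to $(Y,cA)$. Conversely every stable map arises in this way, by Bertini's theorem.

We take this open substack as $\M_{n,a,v}(Y,H)$ when $H=cA$ is ample. Theorem \ref{thm:quasimaps} then follows from Propositions \ref{prop:algebraic}, \ref{prop:proper} and \ref{prop:CM}.

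When $H$ is merely nef, fix $c$ and $A$ with $cA-H$ nef. We let $\M_{n,a,v}(Y,H)$ be the open substack of $\M_{n,a,v}(Y,cA)$ on which $K_X+D+p^*H$ is ample, so that $v$ is measured using $cA$. In all cases the coarse space is quasi-projective, and is projective as soon as the stack is proper.

\begin{remark}
There are several conventions for families of pairs over a non-reduced base, and that of \cite{DR} is slightly different from the one above. This only affects the nilpotent structure of the moduli space, and so has no bearing on properness or on ampleness of $\lambda$.
\end{remark}

Consider a family of stable maps $(X^\circ,D^\circ)\to Y$ over $T^\circ$. Let $(\bar X^\circ,\bar D^\circ)$ be its normalisation, with the conductor included in $\bar D^\circ$. A \emph{relative model} is an extension $(X^\rel,D^\rel)\to Y\times T$ of $(\bar X^\circ,\bar D^\circ)$, flat and projective over $T$, such that $(X^\rel,D^\rel+X_0^\rel)$ is log canonical and $K_{X^\rel}+D^\rel$ is ample over $Y\times T$. These are the models used in \cite{Ale,DR}.

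\begin{lemma}\label{lem:limit}
After a finite base change a relative model exists. It is unique and commutes with further base change. The family has a limit in $\M_{n,a,v}(Y,H)$ if and only if $K_{X^\rel}+D^\rel+p^*H$ is ample over $T$.
\end{lemma}

\begin{proof}
By Hacon--Xu \cite[Theorem 1.1]{HX}, a dlt pair which is projective over a base has a good minimal model, provided that it has one over an open subset of the base whose preimage meets every log canonical centre. Apply this over $Y\times T$ to the pair $(\tilde X,\Xi^+)$ from the proof of Proposition \ref{prop:proper}. Over $Y\times T^\circ$, a dlt modification of $(\bar X^\circ,\bar D^\circ)$ is a good minimal model. The resulting log canonical model over $Y\times T$ is a relative model, since adding the fibre $\tilde X_0$ does not change it.

Uniqueness follows from Lemma \ref{lem:algebra}, twisted by a large multiple of $A$. The defining properties are preserved by finite base change \cite[Section 2.1]{Kol23}. If the family extends to a family of stable maps over $T$, then the normalisation of the extension is a relative model. This gives one implication.

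Suppose conversely that $K_{X^\rel}+D^\rel+p^*H$ is ample. Then so is $K_{X^\rel}+D^\rel+cp^*A$. Let $X\to T$ be the extension as a family of stable quasimaps. For general $\ell$, both the normalisation of $(X,\Delta_\ell)$ and $(X^\rel,D^\rel+\frac ck\sum p^*\{\ell_j=0\})$ have ample log canonical divisor, and remain log canonical after adding the central fibre. By Lemma \ref{lem:algebra} they are isomorphic, so $X^\rel$ is the normalisation of $X$.

Given $x\in X_0$, choose $\ell_0\in V$ which does not vanish at the image in $Y$ of any point of $X^\rel$ over $x$. Near $x$, the functions $s(\ell_j)/s(\ell_0)$ are regular on $X^\circ$ and at the generic points of $X_0$, where $X$ is normal. They are thus regular, as $X$ is $S_2$. Since $\ell$ spans $V$, one of them is non-zero at $x$, and then $x\notin G_j$. So the base locus is empty. Finally $K_X+D+p^*H$ is ample, because it is ample on the normalisation.
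\end{proof}

\section{Properness criteria}

By Lemma \ref{lem:limit}, Theorem \ref{thm:criterion} is a statement about ampleness on relative models. We prove its two directions in turn.

\subsection{Degenerations from tails}

\begin{proposition}\label{prop:necessary}
Suppose that $\M_{n,\emptyset,v}(Y,H)$ is proper for all $v$. Then $K_Z+F+g^*H$ is big for every tail of dimension $d\leq n$.
\end{proposition}

\begin{proof}
Write $N\sim_\Q g^*A$. As $g$ is generically finite, $Z$ has a canonical model $Z_c$ over $Y$ \cite[Theorem 1.2]{BCHM}. We may replace $Z$ by a higher log smooth model and $N$ by its pullback, since bigness there implies bigness on $Z$ by pushing forward. So assume that $Z\to Z_c$ is a morphism.

Choose $m$ large and divisible, so that $K_{Z_c}+mA$ is ample, $mA$ is very ample, and $mN$ is the divisor of a section $\sigma$ of $g^*(mA)$. Let $\rho$ be the pullback of a general section of $2mA$. Both sections descend to $Z_c$. Let $\tau$ be the coordinate on $T=\mathbb A^1$, and let
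$$\tilde X\to Z\times T\quad\text{and}\quad X\to Z_c\times T$$
be the double covers defined by
$$y^2=\sigma^2+\tau\rho.$$
The divisor of $\rho$ on $Z$ is smooth and non-empty. After shrinking $T$, the same is true of $\sigma^2+\tau\rho$ for $\tau\neq0$, so $\tilde X^\circ\to T^\circ$ is smooth with connected fibres. The canonical divisors of $\tilde X^\circ$ and $X^\circ$ are the pullbacks of $K_Z+mA$ and $K_{Z_c}+mA$ respectively. Hence $X^\circ$ and its fibres have canonical singularities, and $K_{X^\circ}$ is ample. As $H$ is nef, $X^\circ\to Y$ is a family of $d$-dimensional stable maps.

After a base change, let $X^\rel$ be its relative model. Let $M$ be a product of $n-d$ curves of genus two. Then $X^\circ\times M\to Y$ is a family of $n$-dimensional stable maps, with relative model $X^\rel\times M$. By hypothesis and Lemma \ref{lem:limit},
$$L=K_{X^\rel}+X^\rel_0+p^*H$$
is ample.

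The divisor $\{\tau=0,\ y=\sigma\}$ in $\tilde X$ is a copy of $Z$, and $\tilde X\to T$ is smooth along $Z\setminus F$. Let $\hat X$ be a log resolution of the base change of $(\tilde X,\tilde X_0)$ which is an isomorphism wherever $\tilde X\to T$ is smooth. Write $\Theta$ for its reduced central fibre and $\hat S$ for the transform of $Z$. Then $\hat F=(\Theta-\hat S)|_{\hat S}$ is reduced and lies over $F$. The image of $\hat S$ in $Y$ has dimension $d$, so the centre of $\hat S$ on $X^\rel$ is a prime divisor $S$.

Let $q$ be large and divisible. The sections of $qL$ are also sections of $q(K_{\hat X}+\Theta+H)$, because $X^\circ$ is canonical and $(X^\rel,X_0^\rel)$ is log canonical. Such a section vanishes on $S$ if and only if it vanishes on $\hat S$. Serre vanishing on $X^\rel$, adjunction on $\hat S$ and pushforward to $Z$ now give
$$h^0(S,qL|_S)\leq h^0\big(\hat S,q(K_{\hat S}+\hat F+H)\big)\leq h^0\big(Z,q(K_Z+F+g^*H)\big).$$
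The left hand side grows like $q^d$, which proves the result.
\end{proof}

\subsection{Tails from degenerations}

A relative model may fail to be ample only along a subset of high codimension, in which case no component of its central fibre provides a tail. We find one instead in the graph of a flip. We use the following results of the minimal model program.

\begin{enumerate}[(M1)]
\item Let $(X,\Delta)$ be log canonical and projective over $T$. A $(K_X+\Delta)$-negative extremal ray $R$ is spanned by a rational curve and has a contraction $\phi:X\to W$. Line bundles of degree zero on $R$ descend to $W$ \cite[Theorem 1.1]{Fuj11}.
\item If moreover $\Delta$ is rational and $\phi$ is birational, then $(X,\Delta)$ has a log canonical model over $W$ \cite[Theorem 1.1]{Bir}, \cite[Theorem 1.6]{HX}.
\item For a $\Q$-factorial klt pair which is projective and birational over a base, any minimal model program with scaling terminates, and the resulting log canonical divisor is relatively semi-ample \cite[Corollaries 1.4.2 and 3.9.2]{BCHM}.
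\end{enumerate}

\begin{proposition}\label{prop:tail}
Let $X$ be a normal variety of dimension $n+1$, flat and projective over $T$, with $(X,D+X_0)$ log canonical. Let $p:X\to Y$ be a morphism such that $K_X+D$ is ample over $Y\times T$. Suppose that $L=K_X+D+p^*H$ is ample over $T^\circ$ but not over $T$. Then there are a tail $(Z,N,g)$ of dimension at most $n$ and a rational number $t_0>0$ such that:
\begin{enumerate}[(i)]
\item the pullback of every line bundle on $Y$ is numerically a multiple of $N$, and $g^*H\equiv hN$ with $0\leq h\leq t_0$;
\item $K_Z+F+t_0N$ is not big.
\end{enumerate}
In particular $K_Z+F+g^*H$ is not big.
\end{proposition}

\begin{proof}
Fix an ample line bundle $A$ on $Y$.

\emph{Step 1: an extremal contraction.} By Kleiman's criterion there is an extremal ray $R\subset\overline{NE}(X/T)$ with $L.R\leq0$. As $H$ is nef, $(K_X+D).R\leq0$.

Choose an ample $\Q$-divisor $M$ on $X$ such that $L-M$ is ample on $X^\circ$. Every log canonical centre of $(X,D)$ meets $X^\circ$, because $(X,D+X_0)$ is log canonical. Sections over $X^\circ$ extend to $X$ after multiplying by a power of a local parameter at $0\in T$. Hence there is an effective $\Omega\sim_\Q L-M$ containing no log canonical centre of $(X,D)$. For small rational $\epsilon>0$ the pair $(X,\Delta=D+\epsilon\Omega)$ is log canonical, and $(K_X+\Delta).R<0$.

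Let $\phi:X\to W$ be the contraction of $R$ given by (M1). It is an isomorphism over $T^\circ$. No curve in $R$ is contracted by $p$, since $L$ is positive on the curves contracted to a point of $Y\times T$. Thus $A.R>0$. Set
$$h=\frac{H.R}{A.R},\qquad t_0=\frac{-(K_X+D).R}{A.R},$$
so that $0\leq h\leq t_0$ and
\begin{equation}\label{eq:trivial}
K_X+D+t_0A\sim_{\Q,W}0.
\end{equation}
If $t_0=0$ then $h=0$. In this case let $Z=\pr^1$ be the normalisation of a rational curve $C$ spanning $R$, and let $N$ be a point with multiplicity $A.C$. The statement then holds with $1/(A.C)$ in place of $t_0$. From now on assume $t_0>0$.

\emph{Step 2: construction of the tail.} Let $(X^+,\Delta^+)$ be the log canonical model of $(X,\Delta)$ over $W$. Let $\Gamma$ be the normalisation of the graph of $X\dashrightarrow X^+$, with projections $\alpha$ to $X$ and $\beta$ to $X^+$. As $A$ is $\phi$-ample, it is $\beta$-ample on $\Gamma$, so the fibres of $\beta$ are finite over $Y$.

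The divisor $\alpha^*(K_X+\Delta)-\beta^*(K_{X^+}+\Delta^+)$ is effective, $\beta$-exceptional and supported over $0$. It is non-zero, because $K_X+\Delta$ is not $\phi$-nef. By (M1), $K_X+\Delta$ is $\Q$-linearly equivalent over $W$ to a negative multiple of $A$. So a positive multiple $E$ of this exceptional divisor satisfies
\begin{equation}\label{eq:E}
E\sim_{\Q,X^+}-A.
\end{equation}
Let $\kappa>0$ be the smallest number such that
$$N=\kappa\Gamma_0-E$$
is effective. Then $N\sim_{\Q,X^+}A$, and some component $S$ of $\Gamma_0$ does not occur in $N$. This component has positive coefficient in $E$, so it is $\beta$-exceptional.

Let $\hat X\to\Gamma$ be a log resolution of $(\Gamma,\Gamma_0)$, with reduced central fibre $\Theta$. We keep the notation $\alpha,\beta$ for the induced maps, $E,N$ for the pullbacks, and $S$ for the strict transform. Put $F_S=\Supp (N|_S)$. Let $Z$ be a very general fibre of the Stein factorisation of $S\to\beta(S)$, and let $g:Z\to Y$ be the induced map.

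Then $1\leq\dim Z\leq n$, the map $g$ is generically finite onto its image, and $N|_Z\sim_\Q g^*A$ is effective with simple normal crossing support. So $(Z,N|_Z,g)$ is a tail. It satisfies $(i)$, since $\alpha(Z)$ lies in a fibre of $\phi$. Bigness is an open condition, so to prove $(ii)$ it is enough to show that for every rational $t\in(0,t_0)$,
\begin{equation}\label{eq:goal}
K_S+F_S+tN|_S\ \text{ is not big over }\beta(S).
\end{equation}

\emph{Step 3: a minimal model program contracting $S$.} Subtracting a small multiple of $\hat X_0$ from $\Theta$ gives a klt pair without changing any intersection numbers over $T$, so (M3) applies to the two programs below.

First run a $(K_{\hat X}+\Theta)$-program over $\Gamma$, with scaling of an ample divisor. On the resulting model $A$ is still semi-ample, and $K+\Theta$ is semi-ample over $\Gamma$. Since $A$ is $\beta$-ample on $\Gamma$, the divisor $K+\Theta+t'A$ is nef over $X^+$ for some rational $t'>t$. Choose a general effective $A'\sim_\Q A$ with small coefficients, so that the boundary $\Theta+t'A'$ is dlt and $\lfloor t'A'\rfloor=0$. Then run a $(K+\Theta+tA')$-program over $X^+$ with scaling of $(t'-t)A'$.

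Together these give a sequence
$$\hat X=X^{(0)}\dashrightarrow X^{(1)}\dashrightarrow\cdots\dashrightarrow X^{(e)}$$
of flips and divisorial contractions over $X^+$. Denote pushforwards to $X^{(i)}$ by a subscript $i$, and write $K_i$ for its canonical divisor. Each $(X^{(i)},\Theta_i)$ is $\Q$-factorial and dlt, and $K_e+\Theta_e+tN_e$ is nef over $X^+$. The ray $R_i$ contracted at the $i$-th step satisfies
\begin{equation}\label{eq:rays}
(K_i+\Theta_i+tN_i).R_i<0,\qquad N_i.R_i\geq0.
\end{equation}
Indeed $N_i.R_i$ is zero in the first program, and positive in the second by the definition of scaling.

Consider the divisor
$$B=K_{\hat X}+\Theta-\alpha^*(K_X+D+X_0)+(t_0-t)E.$$
By \eqref{eq:trivial} and \eqref{eq:E}, we have $B\sim_{\Q,X^+}K_{\hat X}+\Theta+tN$. Since $X\dashrightarrow X^+$ extracts no divisors, $\beta_*B$ is minus the pushforward of $D$, so $\beta_*B\leq 0$. As $B_e$ is nef over $X^+$, the negativity lemma \cite[Lemma 3.39]{KM} gives $B_e\leq0$.

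On the other hand, the coefficient of $S$ in $B$ is the log discrepancy of $S$ with respect to $(X,D+X_0)$, plus $t_0-t$ times its coefficient in $E$. This is positive. Hence $S$ is contracted at some step, say the $i$-th. Then $S_i$ is covered by curves in $R_i$, and by \eqref{eq:rays}
\begin{equation}\label{eq:notbig}
(K_i+\Theta_i+tN_i)|_{S_i}\ \text{ is not big over }\beta(S).
\end{equation}

\emph{Step 4: comparison of $S$ with $S_i$.} By dlt adjunction \cite[Section 4.2]{Kol13}, $S_i$ is normal and $(K_i+\Theta_i)|_{S_i}=K_{S_i}+\Diff$. Here $\Diff$ is effective, and has coefficient one along every prime divisor of $S_i$ lying in another component of $\Theta_i$.

By the second inequality in \eqref{eq:rays} and the negativity lemma, the pullback of $N_j$ to a common resolution is at most the pullback of $N_{j+1}$. None of these pullbacks contains the transform of $S$ for $j\leq i$. Restricting them, we obtain a smooth variety $S'$ with birational morphisms $u:S'\to S$ and $w:S'\to S_i$ such that
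\begin{equation}\label{eq:monotone}
u^*(N|_S)\leq w^*(N_i|_{S_i}).
\end{equation}
Let $F'=\Supp u^*(N|_S)$. By \eqref{eq:monotone}, each component of $w_*F'$ lies in $\Supp N_i$, and so in a component of $\Theta_i$ other than $S_i$. Therefore $w_*F'\leq\Diff$, and
$$w_*\big(K_{S'}+F'+tu^*(N|_S)\big)\leq(K_i+\Theta_i+tN_i)|_{S_i}.$$
Moreover $K_{S'}+F'\geq u^*(K_S+F_S)$, because $(S,F_S)$ is log smooth and $F'$ is the reduced preimage of $F_S$. So if $K_S+F_S+tN|_S$ were big over $\beta(S)$, the divisor in \eqref{eq:notbig} would be too. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Clearly $(i)$ implies $(ii)$, and $(ii)$ implies $(iii)$ by Proposition \ref{prop:necessary}. Assume $(iii)$, and take a family of stable maps over $T^\circ$. By Proposition \ref{prop:tail}, the divisor $K_{X^\rel}+D^\rel+p^*H$ is ample on each connected component of the relative model. By Lemma \ref{lem:limit} the family has a limit. So $\M_{n,a,v}(Y,H)$ is proper, and its coarse space, being quasi-projective, is projective.
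\end{proof}

\section{Rational curves}

The optimal constant in bend-and-break on a $d$-dimensional variety is $d+1$ \cite{JLR}. On a tail it drops to $d$, because curves with prescribed intersection with $N$ are described by points of an affine space.

\begin{proposition}\label{prop:bend}
Let $(Z,N,g)$ be a tail of dimension $d$, with $N\sim_\Q g^*A$. Suppose that $K_Z+F+tN$ is not big for some $t>0$. Then $g(Z)$ is covered by rational curves of $A$-degree at most $d/t$.
\end{proposition}

\begin{proof}
After rescaling $A$, $N$ and $t$, we may assume that $A$ is the hyperplane bundle of an embedding of $Y$, with coordinates $y_0,\ldots,y_r$, and that $N$ is the divisor of a section $\sigma$ of $g^*A$. Set $e=\lfloor d/t\rfloor$. The union $\Sigma$ of the rational curves in $g(Z)$ of degree at most $e$ is closed. Suppose that $\Sigma\neq g(Z)$.

Choose $t'$ with $d/(e+1)<t'<t$. As $N$ is big, $K_Z+F+t'N$ is not pseudo-effective. By \cite[Theorem 0.2]{BDPP}, it is negative on a covering family of curves. Let $f:C\to Z$ be the normalisation of a general member, of genus $\gamma$, so that
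\begin{equation}\label{eq:b}
b:=-(K_Z+F).C>t'\,N.C\geq 0.
\end{equation}
There is a dense open $C^\circ\subset C$ such that $f(C^\circ)$ avoids $F\cup g^{-1}(\Sigma)$, and $g$ is quasi-finite at every point of $f(C^\circ)$.

Spread these data out over a finitely generated ring. The locus swept out by rational curves of degree at most $e$ is constructible, being the image of a scheme of finite type. So all the properties above hold on a general geometric closed fibre, and we may work in positive characteristic.

Let $f_q:C_q\to Z$ be the composite of $f$ with a Frobenius morphism of large degree $q$. Put $k=\lfloor qb/d\rfloor-\gamma$, and choose distinct points $x_1,\ldots,x_k\in C_q$ over $C^\circ$. Consider the scheme of morphisms $\psi:C_q\to Z$ such that $\psi(x_i)=f_q(x_i)$ for all $i$, and such that for each component $F_j$ of $F$, the pullback by $\psi$ of its equation vanishes on the subscheme $f_q^*F_j$. The second condition is given by $qF.C$ equations. By Mori's estimate \cite[Theorem II.1.7]{Kol96}, this scheme has dimension at least
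$$-qK_Z.C+d(1-\gamma)-dk-qF.C\geq d\geq1$$
at $f_q$. So there is a non-constant family $\psi_z$ of such morphisms, containing $f_q$ and parametrised by a smooth connected curve $B$. No $\psi_z$ has image in $F$, so comparing degrees gives $\psi_z^*F_j=f_q^*F_j$. Hence $\psi_z^*N=f_q^*N$ for every $z\in B$.

The rational functions $u_j=(y_j/\sigma)\circ\psi_z$ therefore define a morphism
$$u=(u_0,\ldots,u_r):B\to H^0\big(C_q,\scO(f_q^*N)\big)^{r+1},\qquad g\circ\psi_z=[u_0:\cdots:u_r].$$
This morphism is non-constant. Otherwise, for each $x$ over $C^\circ$ the point $\psi_z(x)$ would stay in a fibre of $g$ in which $f_q(x)$ is isolated, and the family would be constant. So $u$ has a pole, of order $m>0$ say, at some point $\infty$ of the smooth completion $\bar B$ of $B$.

Let $\tau$ be a local parameter at $\infty$. Near $C_q\times\{\infty\}$ the sections $\tau^mu_j$ are regular, have no common zero with $\tau\neq0$, and do not all vanish identically on $\tau=0$. They all vanish at each $(x_i,\infty)$, because the values $u_j(x_i)$ do not depend on $z$. Thus every $(x_i,\infty)$ is a point of indeterminacy of the rational map $C_q\times\bar B\dashrightarrow g(Z)$.

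Resolve this map by blowing up points. The exceptional tree over $(x_i,\infty)$ has connected image of positive dimension. This image contains $g(f_q(x_i))$, since the curve $\{x_i\}\times\bar B$ is contracted to that point. So some component of the tree maps onto a rational curve through $g(f_q(x_i))$, which has degree at least $e+1$ by the choice of $C^\circ$. The whole fibre over $\infty$ has $A$-degree $qN.C$, and so
$$k(e+1)\leq qN.C.$$
Letting $q\to\infty$ gives $b\leq\frac d{e+1}N.C\leq t'N.C$, which contradicts \eqref{eq:b}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
$(i)$ If some $\M_{n,a,v}(Y,H)$ is not proper, then Lemma \ref{lem:limit} and Proposition \ref{prop:tail} give a tail of dimension $d\leq n$ such that $K_Z+F+t_0N$ is not big and $g^*H\equiv hN$ with $0\leq h\leq t_0$. By Proposition \ref{prop:bend}, the $d$-dimensional variety $g(Z)$ is covered by rational curves $C$ with
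$$H.C=hA.C\leq t_0A.C\leq d.$$

$(ii)$ The normalisation of a rational curve $C$, with $N$ supported at one point, is a tail on which $K_Z+F+g^*H$ has degree $H.C-1$.

$(iii)$ A linear subspace of dimension $d=\min\{n,r_i\}$ in the $i$-th factor, with $F$ a hyperplane, is a tail with $K_Z+F+g^*H=\scO(c_i-d)$. This proves necessity.

Conversely, suppose that properness fails, and take the tail and the curves $C$ from $(i)$. The pullback to $Z$ of the hyperplane class of some factor $\pr^{r_i}$ is numerically non-zero. By Proposition \ref{prop:tail} $(i)$, it is a positive multiple of $N$. It is therefore big, so $d\leq r_i$, and it has degree at least one on $C$. Hence $c_i\leq H.C\leq d\leq\min\{n,r_i\}$.
\end{proof}

\begin{remark}\label{rmk:quadric}
Let $n\geq2$ and $H=\scO_Y(c)$, where $Y$ is a smooth quadric surface, a plane or a smooth quadric threefold. In each case the least degree of a rational curve is $c$. By Theorem \ref{thm:bounds} $(iii)$, the moduli spaces are all proper exactly when $c>1$ in the first case, and exactly when $c>2$ in the second.

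The threefold contains no plane, but it does contain a quadric cone. Its resolution is the Hirzebruch surface $\mathbb F_2$, with negative section $C_0$ and fibre $C_1$, and $N=C_0+2C_1$ makes this a tail. Here
$$K_Z+F+g^*H=(c-1)C_0+(2c-3)C_1,$$
so properness requires $c>3/2$. Thus singular subvarieties of a smooth target can impose conditions that are not seen by its linear subspaces.
\end{remark}

\end{document}
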